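# A Wiener criterion for the exponential type of a measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for the exponential type of an arbitrary measure of polynomial growth on the line. The type is the critical parameter for the convergence of one explicit series over dyadic intervals. Each term depends on finitely many moments of the measure on one interval. The same series solves the gap problem and its weighted version. For Frostman measures we obtain a capacity test that decides between type zero and type infinity. In particular, we characterize the measurable sets that carry an $L^2$ function with a spectral gap. We also answer Poltoratski's question on measures of infinite type. The proof of the formula uses only classical function theory.

## 1. Introduction

The *exponential type* $T_\mu\in[0,\infty]$ of a finite positive measure $\mu$ on $\mathbb R$ is the infimum of those $T>0$ for which $\{e^{isx}:0\le s\le T\}$ is complete in $L^2(\mu)$. It is the observation time needed to determine a stationary process with spectral measure $\mu$. The *type problem*, which goes back to Kolmogorov, Wiener and Krein, asks for an effective computation of $T_\mu$; see [BS, P2, P4].

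A *spectral gap* of a measure $\nu$ is an interval on which $\hat\nu(s)=\int e^{-isx}d\nu(x)$ vanishes. By duality, $T_\mu$ is the supremum of the lengths of spectral gaps of nonzero measures $f\mu$ with $f\in L^2(\mu)$. We put $\sup\emptyset=0$ and $\inf\emptyset=\infty$.

A positive measure $\mu$ has *polynomial growth* if $\tilde\mu=(1+x^2)^{-N}\mu$ is finite for some integer $N\ge0$. One then sets $T_\mu=T_{\tilde\mu}$, which does not depend on $N$ [P2, P3].

### 1.1. Previous results

Krein [Kr] proved that $T_{w\,dx}=\infty$ if $\log w$ is Poisson summable. Theorems of Levinson, Beurling and de Branges give type zero under fast decay or long gaps in the support; see [Ko, P2]. Benedicks [Be2] treated certain unions of intervals. Mitkovski and Poltoratski [MP] solved the gap problem for separated sequences. Borichev and Sodin [BS] proved that the type is stable under exponentially small perturbations.

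The best general results are due to Poltoratski. A *short partition* is a partition of $\mathbb R$ into intervals $I_k=(a_k,a_{k+1}]$ with $a_0=0$, $|I_k|\to\infty$ and $\sum|I_k|^2/(1+\operatorname{dist}^2(0,I_k))<\infty$. An increasing sequence $\Lambda=(\lambda_n)_{n\in\mathbb Z}$ is *$d$-uniform* if, for some short partition, $\Delta_k=\#(\Lambda\cap I_k)=(d+o(1))|I_k|$ and

$$\sum_k\frac{\Delta_k^2\log|I_k|-\sum_{\lambda\ne\lambda'\in\Lambda\cap I_k}\log|\lambda-\lambda'|}{1+\operatorname{dist}^2(0,I_k)}<\infty. \tag{1}$$

* In [P1] he showed that the supremal gap of measures on a closed set $X$ is $2\pi\sup\{d: X\text{ contains a $d$-uniform sequence}\}$.
* In [P2] he characterized the type. One has $T_\mu\ge2\pi d_0$ if and only if, for every $d<d_0$ and every lower semicontinuous $W\ge1$ in $L^1(\mu)$ tending to infinity, there is a $d$-uniform $\Lambda\subset\operatorname{supp}\mu$ with $\sum\log W(\lambda_n)/(1+\lambda_n^2)<\infty$.
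* In [P3] he removed the weights under the a priori assumption $T_\mu<\infty$, and asked whether that assumption can be dropped. He deduced that a Frostman measure has type $0$ or $\infty$. That theorem does not say which case occurs.

These criteria require a search over sequences and partitions and, in general, a test against all weights. The formula below has no such auxiliary objects.

### 1.2. New results

Let $\mathcal D$ be the set of dyadic intervals $(k2^m,(k+1)2^m]$ with $k\in\mathbb Z$ and $m\ge0$. Let $x_I$ be the centre of $I$, and put

$$z_I=x_I+i|I|,\qquad w(I)=\frac{|I|^2}{|z_I|^2}=\frac1{1+(k+\frac12)^2}.$$

A family $\mathcal F\subset\mathcal D$ is *short* if $\sum_{I\in\mathcal F}w(I)<\infty$, and *long* otherwise. Its members need not be disjoint. Let

$$\mathcal E_n(I)=\min\Big\{\Big(\int_I|P|^2d\mu\Big)^{1/2}:\ P\text{ monic of degree }n\Big\}.$$

Explicitly, $\mathcal E_n(I)^2=D_n/D_{n-1}$, where $D_n=\det\big(\int_Ix^{j+l}d\mu\big)_{j,l=0}^n$, and $\mathcal E_n(I)=0$ if $D_n=0$. Call $I$ *$(d,c)$-thin* if

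$$\mathcal E_n(I)\le(c|I|)^n\qquad\text{for } n=\lceil d|I|\rceil .$$

**Theorem 1 (type formula).** *Let $\mu$ have polynomial growth. Fix any $0<c<1/(2e)$, for example $c=1/6$. For $d>0$ put*

$$S_\mu(d)=\sum_{I\in\mathcal D\ \ (d,c)\text{-thin}}w(I).$$

*If $S_\mu(d)=\infty$, then $T_\mu\le2\pi d$. If $S_\mu(d)<\infty$, then $T_\mu\ge2\pi d$. Hence*

$$\boxed{\,T_\mu=2\pi\sup\{d>0:\ S_\mu(d)<\infty\}.\,}$$

*The theorem is false for every $c>1/(2e)$.*

There is also a geometric form. Let $N_\mu(I)\in[1,\infty]$ be the least degree $n\geq 1$ of a monic $P$ whose lemniscate $\{|P|\le(|I|/6)^n\}$ covers $I$ up to $\mu$-measure at most $e^{-|I|}$. Then

$$T_\mu=2\pi\inf\big\{d>0:\ \{I\in\mathcal D:N_\mu(I)\le d|I|\}\text{ is long}\big\}. \tag{2}$$

Thus the type of every measure is an interior density of Beurling–Malliavin form [BM], with $N_\mu(I)$ in place of the number of points in $I$.

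For a lower semicontinuous $W:\mathbb R\to[1,\infty]$, let $G_W$ be the supremal length of spectral gaps of nonzero measures $\nu$ with $\int W\,d|\nu|<\infty$. The gap problem for a closed set $X$ is the case $W=1$ on $X$ and $W=\infty$ elsewhere.

**Theorem 2 (gap formula).** *Fix $0<c<1/(2e)$ and $d>0$. Consider the $I\in\mathcal D$ for which some monic $P$ of degree $n=\lceil d|I|\rceil$ satisfies $|P|\le(c|I|)^nW$ on $I$. If this family is long, then $G_W\le2\pi d$. If it is short, then $G_W\ge2\pi d$.*

Call $\mu$ *Frostman* if, for some $C,\alpha>0$, we have $\mu(J)\le C|J|^\alpha$ for all intervals with $|J|\le1$. Write $\operatorname{cap}$ for logarithmic capacity, so that $\operatorname{cap}\bar I=|I|/4$. Fix any $0<c<1/4$. Call $I\in\mathcal D$ *deficient* if there is a compact $E\subset\bar I$ with

$$\operatorname{cap}E\le c|I|,\qquad \mu(I\setminus E)\le e^{-|I|}.$$

**Theorem 3 (capacity test).**

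(a) *If $\mu$ has polynomial growth and the deficient intervals form a short family, then $T_\mu=\infty$.*

(b) *If $\mu$ is Frostman and the deficient intervals form a long family, then $T_\mu=0$.*

(c) *No weaker gauge condition implies that the type is $0$ or $\infty$. Namely, let $h:(0,1]\to(0,1]$ be nondecreasing, with $h(1)=1$ and $h(r)/r$ nonincreasing. Suppose that $h(r)$ is not $O(r^\alpha)$ for any $\alpha>0$. Then some absolutely continuous $\mu$ has $T_\mu=2\pi$ and $\mu(J)\le4h(|J|)$ for $|J|\le1$.*

Taking $\mu=\mathbf 1_X\,dx$ turns Beurling's gap theorem into an equivalence.

**Corollary.** *A measurable set $X\subset\mathbb R$ carries a nonzero $L^2$ function with a spectral gap if and only if the deficient intervals of $\mathbf 1_X\,dx$ form a short family. In that case it carries such functions with arbitrarily long gaps.*

Finally, we answer the question of [P3, §5]. Let $\lambda_n^*$ be the closed interval centred at $\lambda_n$ of length $\frac13\operatorname{dist}(\lambda_n,\Lambda\setminus\{\lambda_n\})$.

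**Theorem 4.** *For every $\mu$ of polynomial growth, of finite or infinite type,*

$$T_\mu=2\pi\sup\Big\{d:\ \sum_n\frac{\log\mu(\lambda_n^*)}{1+n^2}>-\infty\ \text{ for some $d$-uniform }\Lambda\Big\}.$$

### 1.3. Method

Both halves of Theorem 1 are proved by touching a subharmonic function from above and examining the point of contact. Theorems 1–3 use neither the Beurling–Malliavin theorems nor the gap and type theorems of [P1–P3].

Several ingredients have predecessors. Lemma 2 is a version of Nazarov's majorant lemma [MNH]. Lemma 3 is a form of the classical minimal thinness theorem [LF]. We derive both from one selection lemma. Contact sets of majorants appear in Koosis's treatment of the multiplier theorem [Ko]. The comparison in §3 is related to Rakhmanov's constrained equilibrium problem [Rk]. Conditions resembling that of Theorem 3 occur in Andrievskii's description [A] of the Martin boundary of Denjoy domains, following Benedicks [Be1].

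Standard potential theory can be found in [Ra]. Throughout, $z=x+iy$ and $U^\sigma(z)=\int\log|z-t|\,d\sigma(t)$.

## 2. Three lemmas on dyadic intervals

The finite sets $\mathcal D_j=\{I\in\mathcal D:2^j\le|z_I|<2^{j+1}\}$, $j\ge0$, partition $\mathcal D$. We use two simple facts.

* **(S1)** For each $A$, the family $\{I:|I|\le A|z_I|^{1/2}\}$ is short, because its part in $\mathcal D_j$ has total weight $O(2^{-j/2})$. In particular, intervals of bounded length form a short family.
* **(S2)** The parents of the members of a short family form a short family, because the parent of $I$ has weight at most $16w(I)$.

Let $3I$ be the closed interval concentric with $I$ and three times as long. Put

$$s_I(x)=\frac{|I|^2}{|x-z_I|^2}.$$

**Lemma 1 (selection).** *Every finite $\mathcal F\subset\mathcal D$ has a subfamily $\mathcal G$ such that*

$$\sum_{J\in\mathcal G}s_J\le14\ \text{ on }\mathbb R,\qquad \sum_{J\in\mathcal G}|J|s_J\ge\frac{|I|}4\ \text{ on }3I\ \text{ for every }I\in\mathcal F.$$

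*Proof.* Go through $\mathcal F$ in order of decreasing length. Keep $I$ unless the sum of $|J|s_J$ over the kept intervals with $|J|>|I|$ is at least $|I|$ everywhere on $3I$. Since $s_I\ge1/4$ on $3I$, the second inequality holds.

Fix $x$. The dyadic intervals of any one length contribute at most $1+\pi<5$ to $\sum s_J(x)$. Suppose that the sum over $\mathcal G$ exceeds $6$. Let $t$ be the largest dyadic length for which

$$\sum_{J\in\mathcal G,\ |J|\ge t}s_J(x)>6 .$$

This partial sum is at most $11$.

If $|u-u'|\le2$, then $1+u'^2\le6(1+u^2)$. Hence $s_J\ge s_J(x)/6$ on $[x-2t,x+2t]$ whenever $|J|\ge t$. It follows that $\sum_{J\in\mathcal G,\,|J|\ge t}|J|s_J\ge t$ on that interval. So no $I$ with $|I|<t$ and $|x_I-x|\le t$ is kept.

The kept intervals of length $2^{-p}t$, $p\ge1$, therefore contribute at most $2\sum_{l\ge0}(2^p+l)^{-2}\le3\cdot2^{-p}$. The total is at most $11+3$. ∎

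**Lemma 2 (majorant).** *Let $\mathcal F$ be short, $\varepsilon>0$ and $K\ge1$. There is an $\varepsilon$-Lipschitz function $H:\mathbb C\to[0,\infty)$, harmonic off $\mathbb R$, such that $H(x)\ge K|I|$ whenever $I\in\mathcal F$, $x\in\mathbb R$ and $|x-x_I|\le K|I|$.*

*Proof.* We first construct a $43$-Lipschitz $H_0\ge0$, harmonic off $\mathbb R$, with $H_0\ge|I|/144$ on $3I$ for all $I\in\mathcal F$. Finitely many intervals can be handled by adding a constant. So we may assume $\sum_{\mathcal F}w(I)\le1/10$, which gives $|x_I|\ge3|I|$ for $I\in\mathcal F$.

Apply Lemma 1 to each $\mathcal F\cap\mathcal D_j$ to get $\mathcal G_j$, and let $\mathcal G=\bigcup\mathcal G_j$. Given $x$, the $J$ with $|x|/2\le|z_J|\le2|x|$ lie in at most three of the $\mathcal D_j$. All other $J$ satisfy $s_J(x)\le4w(J)$. Thus $\sum_{\mathcal G}s_J\le43$ on $\mathbb R$.

For $y\ge0$ define the bounded harmonic function

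$$h_J(z)=w(J)\Big(|J|+\operatorname{Re}\frac{i\,\bar z_J^{\,2}}{z-\bar z_J}\Big).$$

Direct computation gives

$$h_J(x)=|J|\,s_J(x)\,\frac{x^2}{|z_J|^2},\qquad |\nabla h_J(z)|=\frac{|J|^2}{|z-\bar z_J|^2}\le s_J(x).$$

So $h_J\ge0$ and $h_J(0)=0$. The partial sums of $H_0=\sum_{\mathcal G}h_J$ are $43$-Lipschitz, increase, and vanish at $0$. Hence the series converges locally uniformly. Extend it by $H_0(\bar z)=H_0(z)$.

If $I\in\mathcal F\cap\mathcal D_j$, $x\in3I$ and $J\in\mathcal G_j$, then $|x|\ge|z_I|/3\ge|z_J|/6$. Therefore

$$H_0(x)\ge\frac1{36}\sum_{J\in\mathcal G_j}|J|s_J(x)\ge\frac{|I|}{144}.$$

Now apply this construction to the $q$-th ancestors of the members of $\mathcal F$. They form a short family by (S2). Then $H=\varepsilon H_0/43$ works as soon as $2^q\ge K$ and $\varepsilon2^q\ge43\cdot144K$. ∎

**Lemma 3 (linear behaviour off a short family).** *Let $f\not\equiv0$ be analytic and of bounded type in the upper half-plane. Put $Q_I=I\times(0,|I|)$. There is $b\in\mathbb R$ such that, for each $\varepsilon>0$, the intervals $I\in\mathcal D$ with*

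$$\iint_{Q_I}\big|\log|f(z)|+by\big|\,dx\,dy>\varepsilon|I|^3 \tag{3}$$

*form a short family.*

*Proof.* Nevanlinna's factorization [dB, Ch. 1] can be written as

$$\log|f(z)|=-by+\int\Gamma(z,\zeta)\,d\rho(\zeta),\qquad\int\frac{d|\rho|(\zeta)}{1+|\zeta|^2}<\infty .$$

Here $\rho$ is a real measure on the closed half-plane. The kernel is

$$\Gamma(z,\zeta)=\frac1{2\operatorname{Im}\zeta}\log\Big|\frac{z-\bar\zeta}{z-\zeta}\Big|\quad(\operatorname{Im}\zeta>0),\qquad \Gamma(z,\zeta)=\frac y{|z-\zeta|^2}\quad(\zeta\in\mathbb R).$$

We have $0\le\Gamma\le y/|z-\zeta|^2$ and $\int_{\mathbb R}\Gamma(x+iy,\zeta)\,dx\le\pi$. Use the first bound if $|\zeta-x_I|\ge3|I|$, and the second otherwise. This gives

$$\iint_{Q_I}\Gamma(z,\zeta)\,dx\,dy\le\frac{C|I|^3}{|z_I-\bar\zeta|^2}.$$

So (3) implies $\int|z_I-\bar\zeta|^{-2}d|\rho|>2\varepsilon'$, where $\varepsilon'=\varepsilon/(2C)$.

Let $\mathcal F_j$ be the set of $I\in\mathcal D_j$ satisfying (3), and let $A_j=\{2^{j-1}\le|\zeta|\le2^{j+2}\}$. For $I\in\mathcal D_j$, the complement of $A_j$ contributes at most $4\int\max(2^j,|\zeta|)^{-2}d|\rho|$ to the last integral. This tends to $0$ as $j\to\infty$. Hence, for large $j$,

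$$\varepsilon'|I|^2\le\int_{A_j}s_I(\operatorname{Re}\zeta)\,d|\rho|(\zeta),\qquad I\in\mathcal F_j .$$

Choose $\mathcal G_j\subset\mathcal F_j$ by Lemma 1. The dyadic intervals containing a given point have distinct lengths, so

$$\sum_{I\in\mathcal F_j}|I|\mathbf 1_I\le2\max_{I\in\mathcal F_j}|I|\mathbf 1_I\le8\sum_{J\in\mathcal G_j}|J|s_J .$$

Integrating, and then using $\sum_{\mathcal G_j}s_J\le14$, we obtain

$$\sum_{I\in\mathcal F_j}|I|^2\le8\pi\sum_{J\in\mathcal G_j}|J|^2\le\frac{112\pi}{\varepsilon'}|\rho|(A_j).$$

Since $\sum_j4^{-j}|\rho|(A_j)<\infty$, the family $\bigcup\mathcal F_j$ is short. ∎

## 3. A long family bounds the gap

**Proposition A.** *Let $c,d,\eta>0$, and let $\nu\ne0$ be a finite complex measure. Suppose that for every $I$ in a long family there is a monic $P$, of degree $1\le n\le\lceil d|I|\rceil$, with*

$$|\nu|\{x\in I:|P(x)|>(c|I|)^n\}\le e^{-\eta|I|}. \tag{4}$$

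(i) *If $c<1/(2e)$, every spectral gap of $\nu$ has length at most $2\pi d$.*

(ii) *If $c<1/4$, every spectral gap has length at most $2\pi Bd$, where $B$ depends only on $c$.*

*Proof.* We prove the bound $2\pi Bd$ whenever there is a probability measure $\tau$ with

$$\operatorname{supp}\tau\subset(0,1),\qquad \tau\le B\,dx,\qquad U^\tau>\log c\ \text{ on }\operatorname{supp}\tau. \tag{5}$$

For (i), take $\tau$ uniform on an interval of length $s<1$. Then $B=1/s$ and $U^\tau\ge\log(s/(2e))$, and we let $s\to1$.

For (ii), convolve the equilibrium measure of $[\delta,1-\delta]$ with the uniform distribution on $[-\delta/2,\delta/2]$. Then $B=1/\delta$, and $U^\tau\ge\log((1-2\delta)/4)>\log c$ for small $\delta$.

**Step 1: reductions.** Suppose that $\nu$ has a gap of length $2a$ with $a>\pi Bd$. After multiplying $\nu$ by an exponential, the gap is $(-a,a)$. The real and imaginary parts of $\nu$ then have the same gap and satisfy (4). So we may assume that $\nu$ is real and $\|\nu\|\le1$.

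Put $\mathcal C\nu(z)=\int(t-z)^{-1}d\nu(t)$. Since $\mathcal C\nu(\bar z)=\overline{\mathcal C\nu(z)}$ and $\nu\ne0$, this function is not identically zero in the upper half-plane. It is of bounded type there, being a difference of two functions with nonnegative imaginary part. Moreover,

$$|\mathcal C\nu(z)|=\Big|\int_a^\infty e^{isz}\hat\nu(s)\,ds\Big|\le\frac{e^{-ay}}y,\qquad y>0. \tag{6}$$

**Step 2: rescaling.** Let $b$ be given by Lemma 3 for $f=\mathcal C\nu$. By that lemma and (S1), the long family contains intervals $I_j$ of length $L_j\ge j$ for which (3) fails with $\varepsilon=1/j$.

Let $\nu_j$ be the image of $\nu$ under the increasing affine map taking $I_j$ to $(0,1]$. Then

$$L_j^{-1}\log|\mathcal C\nu_j(z)|\to-b|y| \tag{7}$$

in $L^1((0,1)\times(-1,1))$. After passing to a subsequence, the convergence holds almost everywhere. By (6), $b\ge a$.

Consider the polynomial attached to $I_j$. Moving its zeros to the nearest points of $\bar I_j$ preserves (4). So does replacing it by a power. Thus we may assume that its zeros lie in $\bar I_j$ and that its degree $n_j$ lies in $[dL_j/2,\ dL_j+1]$.

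Let $p_j$ be the monic polynomial with the rescaled zeros. Along a subsequence, the zero counting measures of $p_j$, divided by $L_j$, converge weakly to a measure $\sigma$ on $[0,1]$ of mass $d'\in[d/2,d]$. Hence

$$L_j^{-1}\log|p_j|\to U^\sigma\quad\text{off }\mathbb R. \tag{8}$$

**Step 3: a limit of subharmonic functions.** Write $\nu_j=\nu_j^0+\nu_j^1+\nu_j^2$. Here $\nu_j^0$ is the part outside $(0,1]$, and $\nu_j^1$ is the part on $(0,1]\cap\{|p_j|\le c^{n_j}\}$. By (4), $\|\nu_j^2\|\le e^{-\eta L_j}$.

Let $\Omega=\{0<x<1,\ |y|<\min(1,\eta/b)\}$. The function

$$g_j(z)=p_j(z)\,\mathcal C\nu_j^0(z)-\int\frac{p_j(t)-p_j(z)}{t-z}\,d\nu_j^1(t)$$

is analytic in $\Omega$, and $|g_j(z)|\le2^{n_j}\big(n_j+1/\min(x,1-x)\big)$. Therefore the functions

$$V_j=\max\big(L_j^{-1}\log|g_j|,\ d'\log c\big)$$

are subharmonic and locally uniformly bounded in $\Omega$. Off the real line,

$$g_j=p_j\cdot(\mathcal C\nu_j-\mathcal C\nu_j^2)-\mathcal C(p_j\nu_j^1).$$

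We have $|\mathcal C\nu_j^2|\le e^{-\eta L_j}/|y|$, and $b|y|<\eta$ in $\Omega$. So by (7) and (8), at almost every point the first term has modulus $\exp\big(L_j(U^\sigma-b|y|+o(1))\big)$. The second term has modulus at most $c^{n_j}/|y|$. Consequently

$$V_j\to V=\max\big(U^\sigma-b|y|,\ d'\log c\big)\quad\text{a.e. in }\Omega .$$

Fix $x_0\in(0,1)$, and let $M_r$ denote the area mean over the disc of small radius $r$ about $x_0$. By bounded convergence, $M_rV$ is nondecreasing in $r$. Also $M_rV\ge M_rU^\sigma-br\ge U^\sigma(x_0)-br$. Together these give

$$M_rV\ge U^\sigma(x_0)\quad\text{for all small }r. \tag{9}$$

**Step 4: the contact point.** The potential $U^\tau$ is continuous. So $U^\sigma-d'U^\tau$ is upper semicontinuous on the Riemann sphere. It is subharmonic off $\operatorname{supp}\tau$ and vanishes at $\infty$. Hence it attains its maximum $m\ge0$ at some $x_0\in\operatorname{supp}\tau$.

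Put $v=d'U^\tau+m-b|y|$. This function is continuous and majorizes $U^\sigma-b|y|$. By (5),

$$v(x_0)=U^\sigma(x_0)>d'\log c .$$

Hence $V\le v$ near $x_0$. On the other hand, with $dx$ denoting length on $\mathbb R$,

$$\Delta v=2\pi d'\tau-2b\,dx\le-2(a-\pi Bd)\,dx .$$

Therefore $M_rV\le M_rv<v(x_0)=U^\sigma(x_0)$ for small $r$. This contradicts (9). ∎

## 4. A short family bounds point evaluations

**Lemma 4.** *Let $0<a<\pi d$. There are $\varepsilon>0$ and $C\ge1$ with the following property. Let $G$ be entire and $x_0\in\mathbb R$, with*

$$|G(x_0)|=1,\qquad\log|G(z)|\le a|y|+\varepsilon|z-x_0|\quad(z\in\mathbb C).$$

*Then for each $R\ge C$ there are $I\in\mathcal D$ and a monic $P$ of degree $n=\lceil d|I|\rceil$ such that*

$$I\subset[x_0-R,x_0+R],\qquad|I|\ge R/C,\qquad|P|\le e^{CR}|I|^n|G|\ \text{ on }I .$$

*Proof.* Choose $\varepsilon,d_1,d_2$ with $d_0:=a/\pi+\varepsilon/2<d_1<d_2<d$. All constants below depend only on these numbers, $a$ and $d$.

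*Claim.* There is $\delta>0$ such that every positive measure $\sigma$ on $[0,1]$ of mass at most $d_2$ admits a dyadic subinterval $I$, with $|I|\ge\delta$, whose closed $\delta$-neighbourhood $I_\delta$ lies in $(0,1)$ and satisfies $\sigma(I_\delta)<d|I|$.

Indeed, by Lebesgue's differentiation theorem, a given $\sigma$ has derivative at most $d_2$ at some point of $(0,1)$. This provides $I$ and $\delta$ for that $\sigma$. The condition $\sigma(I_\delta)<d|I|$ is weak-$*$ open, and our set of measures is weak-$*$ compact. A finite subcover proves the claim.

Let $N(t)$ count the zeros of $G$ in $|z-x_0|\le t$. Jensen's formula gives

$$\int_0^u\frac{N(t)}t\,dt\le2d_0u\qquad(u>0).$$

It follows that $N(2R)\le4ed_0R$. It also follows that $N(r)\le2d_1r$ for some $r\in[(1-d_0/d_1)R,\ R]$. Let $\sigma$ be the counting measure of the real parts of the zeros in $|z-x_0|\le r$.

Put $\kappa=1-d_1/d_2$, and let $\ell$ be the power of $2$ in $(\kappa r/2,\kappa r]$. The dyadic intervals of length $\ell$ inside $[x_0-r,x_0+r]$ have total length at least $2r-2\ell\ge2rd_1/d_2$. So one of them, $J$, satisfies $\sigma(J)\le d_2|J|$.

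Apply the claim, rescaled to $J$. We get a dyadic $I\subset J$ with $|I|\ge\delta\ell\ge R/C_1$. In particular $I\in\mathcal D$ when $R\ge C_1$. Every zero of $G$ within distance $\delta\ell$ of $I$ lies in $|z-x_0|\le r$, so there are fewer than $d|I|$ such zeros. Let $P_0$ be the monic polynomial with exactly these zeros, and let $k\le n$ be its degree.

Let $\Theta$ be the Blaschke product for the disc $|z-x_0|<2R$ formed with the zeros of $G$ in that disc. The harmonic function $\log|G/\Theta|$ is at most $2(a+\varepsilon)R$ and is nonnegative at $x_0$. By Harnack's inequality it is at least $-4(a+\varepsilon)R$ on $I$.

At $x\in I$, the factor of $\Theta$ with zero $\zeta$ has modulus at least $|x-\zeta|/(3R)$. For the zeros of $P_0$, this is at least $|x-\zeta|/(3C_1|I|)$. For the other zeros, it is at least $1/(3C_1)$. There are at most $4ed_0R$ factors, so

$$|G|\ge e^{-C_2R}\,|P_0|/|I|^k\quad\text{on }I .$$

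Take $P(x)=P_0(x)(x-x_I)^{n-k}$ and $C=\max(1,C_1,C_2)$. ∎

Let $\mathcal B_a$ be the space of entire functions of exponential type at most $a$ that tend to $0$ along $\mathbb R$. They satisfy $|F(z)|\le e^{a|y|}\sup_{\mathbb R}|F|$.

**Proposition B.** *Let $\mathcal F$ be short, $0<a<\pi d$ and $0<c<1$. There is $A>0$ with the following property. For every $F\in\mathcal B_a$ with $|F(i)|\ge A$, there are $I\in\mathcal D\setminus\mathcal F$ and a monic $P$ of degree $n=\lceil d|I|\rceil$ such that*

$$|P|\le(c|I|)^n|F|\quad\text{on }I .$$

*Proof.* Take $\varepsilon$ and $C$ from Lemma 4. Put

$$K_1=C+2(d+1)\log(1/c),\qquad K=CK_1 .$$

Let $H$ be given by Lemma 2 for $\mathcal F,\varepsilon,K$. Set $\log A=K+a+H(i)$.

Let $|F(i)|\ge A$. The function $\log|F|-H$ attains its maximum $t$ over $\mathbb R$ at some point $x_0$. In each half-plane, $\log|F|-H-a|y|$ is subharmonic and bounded above. By the Phragmén–Lindelöf principle and the Lipschitz bound on $H$,

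$$\log|F(z)|\le t+H(z)+a|y|\le\log|F(x_0)|+\varepsilon|z-x_0|+a|y| .$$

The first inequality at $z=i$ gives $t\ge K$. Hence

$$R:=\frac{\log|F(x_0)|}{K_1}=\frac{t+H(x_0)}{K_1}\ge C .$$

Apply Lemma 4 to $G=F/F(x_0)$ with this $R$. Since $n\le(d+1)|I|\le2(d+1)R$, we get

$$|P|\le e^{(C-K_1)R}|I|^n|F|\le(c|I|)^n|F|\quad\text{on }I .$$

Finally, $|x_0-x_I|\le R\le K|I|$. If $I$ belonged to $\mathcal F$, Lemma 2 would give

$$H(x_0)\ge K|I|\ge K_1R=t+H(x_0).$$

This is impossible, because $t>0$. ∎

## 5. Proofs of Theorems 1 and 2

We use the following consequence of the Cauchy–Schwarz inequality. If $\nu=f\tilde\mu$ and $\|f\|_{L^2(\tilde\mu)}=1$, then

$$|\nu|(Y)\le\mu(Y)^{1/2}\quad\text{for all Borel sets }Y. \tag{10}$$

**Proof of Theorem 1.** Suppose that $S_\mu(d)=\infty$, and choose $c<c'<1/(2e)$. On a thin interval, the extremal polynomial satisfies

$$\mu\{x\in I:|P|>(c'|I|)^n\}\le(c/c')^{2n}.$$

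By (10), every normalized $\nu=f\tilde\mu$ satisfies (4) with $c'$ in place of $c$ and $\eta=d\log(c'/c)$. Proposition A(i) gives $T_\mu\le2\pi d$.

Suppose that $S_\mu(d)<\infty$, and let $0<a'<a<\pi d$. Apply Proposition B to the family of thin intervals. If $\|F\|_{L^2(\mu)}\le1$ and $|F(i)|\ge A$, then the interval it produces is thin, which is a contradiction. Hence

$$|F(i)|\le A\|F\|_{L^2(\mu)},\qquad F\in\mathcal B_a .$$

Let $\phi(z)=(\sin(\delta z)/z)^{N+2}$, where $(N+2)\delta=a-a'$. Let $q$ be any finite combination of the $e^{isz}$ with $|s|\le a'$. Then $F=\phi\cdot(1-(z-i)q)$ belongs to $\mathcal B_a$, and

$$0<|\phi(i)|=|F(i)|\le A\|F\|_{L^2(\mu)}\le A'\,\big\|(x-i)^{-1}-q\big\|_{L^2(\tilde\mu)},$$

with $A'$ independent of $q$. So these exponentials are incomplete, and $T_\mu\ge2a'$. Letting $a'\to\pi d$ gives $T_\mu\ge2\pi d$.

To see that $1/(2e)$ is sharp, take $\mu=\sum_{k\in\mathbb Z}\delta_k$, which has type $2\pi$. For $n<L=|I|$, the classical formula for the norms of the discrete Chebyshev polynomials is

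$$\mathcal E_n(I)^2=L\prod_{k=1}^n\frac{k^2(L^2-k^2)}{4(4k^2-1)} .$$

For $d<1$ and $n=\lceil dL\rceil$, it gives

$$\lim_{L\to\infty}\frac{\mathcal E_n(I)^{1/n}}L=\frac14\exp\Big(\frac1{2d}\int_0^d\log(1-t^2)\,dt\Big).$$

The right side tends to $1/(2e)$ as $d\to1$. So if $c>1/(2e)$, then $S_\mu(d)=\infty$ for some $d<1$. ∎

**Proof of (2).** If the family in (2) is long, then (10) and Proposition A(i) give $T_\mu\le2\pi d$.

Conversely, let $T_\mu<2\pi d'<2\pi d$ and put $c=e^{-1/d'}/6$. By Theorem 1, the $(d',c)$-thin intervals form a long family. By Chebyshev's inequality, they satisfy $N_\mu(I)\le\lceil d'|I|\rceil$. This is at most $d|I|$ when $|I|$ is large. By (S1), the family in (2) is long. ∎

**Proof of Theorem 2.** Suppose that the family is long. Let $\int W\,d|\nu|=1$ and $c<c'<1/(2e)$. On the set $\{x\in I:|P|>(c'|I|)^n\}$ we have $W>(c'/c)^n$. So this set has $|\nu|$-measure at most $(c/c')^n$, and Proposition A(i) gives $G_W\le2\pi d$.

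Suppose that the family is short, and let $a<\pi d$. As above, Proposition B gives $|F(i)|\le A\sup_{\mathbb R}|F|/W$ for $F\in\mathcal B_a$. By the Hahn–Banach theorem, evaluation at $i$ extends to $C_0(\mathbb R)$ with the same bound. The extension is given by a finite measure $\gamma$. Since $W$ is an increasing limit of nonnegative continuous functions of compact support, $\int W\,d|\gamma|\le A$.

Let $\phi(z)=(\sin(\delta z)/z)^2$ with small $\delta>0$, and put $\nu=(x-i)\phi\,\gamma$. Then $\int W\,d|\nu|<\infty$. Also $\nu\ne0$, because $\int\phi\,d\gamma=\phi(i)\ne0$. For $|s|\le a-2\delta$, the function $(z-i)\phi(z)e^{-isz}$ lies in $\mathcal B_a$ and vanishes at $i$, so $\hat\nu(s)=0$. Hence $G_W\ge2\pi d$. ∎

## 6. Proof of Theorem 3 and the Corollary

**(a)** Let $d\ge1$, and let $I$ be $(d,c/e)$-thin with extremal polynomial $P$. The set $E=\bar I\cap\{|P|\le(c|I|)^n\}$ lies in a lemniscate of capacity $c|I|$. Moreover $\mu(I\setminus E)\le e^{-2n}\le e^{-|I|}$. So $I$ is deficient. Thus the $(d,c/e)$-thin intervals form a short family for every $d\ge1$, and Theorem 1 gives $T_\mu=\infty$.

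**(b)** Fix $c<c_1<c_2<1/4$ and $d>0$. Let $I$ be deficient, and put $n=\lceil d|I|\rceil$. By outer regularity of capacity, we may enlarge $E$ to a nonempty finite union of nondegenerate closed intervals in $\bar I$ with $\operatorname{cap}E\le c_1|I|$. Its equilibrium measure $\omega$ has no atoms, and $U^\omega=\log\operatorname{cap}E$ on $E$.

Choose $t_0<\dots<t_n$ with $\bar I=[t_0,t_n]$ and $\omega([t_{j-1},t_j])=1/n$. Put $P(x)=\prod_{j=1}^n(x-t_j)$.

Let $x\in E\cap[t_{l-1},t_l]$ and $t\in[t_{j-1},t_j]$. Then $|x-t|\ge|x-t_j|$ if $j<l$, and $|x-t|\ge|x-t_{j-1}|$ if $j>l$. Also $|x-t_n|\le|I|$. Therefore

$$\log|P(x)|\le\log|I|+nU^\omega(x)-n\int_{t_{l-1}}^{t_l}\log|x-t|\,d\omega(t).$$

Let $p=\alpha/2$. Jensen's inequality for the probability measure $n\omega|_{[t_{l-1},t_l]}$ gives

$$|P(x)|^p\le|I|^p(c_1|I|)^{np}\,n\int|x-t|^{-p}\,d\omega(t),\qquad x\in E .$$

The Frostman condition gives $\int_I|x-t|^{-p}d\mu(x)\le C|I|$, uniformly in $t$. By Fubini's theorem and Chebyshev's inequality,

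$$\mu\{x\in I:|P|>(c_2|I|)^n\}\le e^{-|I|}+Cn|I|^{1+p}(c_1/c_2)^{np}.$$

For some $\eta>0$, the right side is at most $e^{-2\eta|I|}$ whenever $|I|$ is large. By (S1), (10) and Proposition A(ii), we get $T_\mu\le2\pi Bd$, with $B$ independent of $d$. Let $d\to0$.

**(c)** Choose $r_j\le1/e$ tending to $0$ with $h(r_j)\ge r_j^{1/j^2}$. Let $L_j$ be the power of $2$ with $L_j\le\log(1/r_j)<2L_j$. We choose the $r_j$ so that $L_j$ is strictly increasing.

Define $\mu$ on the cells $(k,k+1]$ as follows. If the cell lies in $J_j=(L_j,2L_j]$, spread mass $h(r_j)$ uniformly on $(k,k+r_j]$. On every other cell, spread mass $1$ uniformly on $(k,k+\frac12]$. An interval $J$ with $|J|\le1$ meets at most two cells, and each contributes at most $2h(|J|)$. So $\mu(J)\le4h(|J|)$.

The polynomial $\prod_{k=L_j}^{2L_j-1}(x-k)$ has modulus at most $r_jL_j!\le e^{-L_j}L_j!$ at $\mu$-almost every point of $J_j$. Since $e^{-2}<1/6$, Stirling's formula shows that $J_j$ is $(1,\frac16)$-thin for large $j$. These intervals form a long family, so $T_\mu\le2\pi$.

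Now let $d<1$. If $I\in\mathcal D$ contains a cell of mass less than $e^{-|I|}$, then $I\subset J_j$ and $|I|<2L_j/j^2$ for some $j$. Such intervals have total weight at most $\sum4/j^2<\infty$.

Consider any other $I$, so long that $n=\lceil d|I|\rceil<|I|$. Let $P$ be its extremal polynomial. In the left halves of $n+1$ consecutive cells of $I$, choose points $\xi_0<\dots<\xi_n$ with $|P(\xi_k)|\le e^{|I|/2}\mathcal E_n(I)$. Since $|\xi_k-\xi_l|\ge|k-l|/2$, Lagrange's formula gives

$$1=\sum_k\frac{P(\xi_k)}{\prod_{l\ne k}(\xi_k-\xi_l)}\le\frac{4^n}{n!}\,e^{|I|/2}\mathcal E_n(I).$$

Thus $I$ is not $(d,c')$-thin if $c'<de^{-1/(2d)}/(4e)$. Theorem 1 gives $T_\mu\ge2\pi d$ for all $d<1$. Hence $T_\mu=2\pi$. ∎

**Proof of the Corollary.** Let $\tilde\mu=\mathbf 1_X(1+x^2)^{-1}dx$. Every measure $f\tilde\mu$ with $f\in L^2(\tilde\mu)$ has its density in $L^2(X)$. Conversely, suppose that $0\ne g\in L^2(X)$ has a spectral gap. For small $\delta$, the measure $g(x)(\sin(\delta x)/x)^2dx$ still has a gap and is of the form $f\tilde\mu$. Now apply (a) and (b). ∎

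## 7. Proof of Theorem 4

A $d$-uniform sequence satisfies $\lambda_n\sim n/d$. So replacing $\mu$ by a multiple of $\tilde\mu$ changes $\log\mu(\lambda_n^*)$ by $O(\log(2+|n|))$. We may therefore assume $\mu(\mathbb R)\le1$.

Poltoratski proved that a $d$-uniform sequence with $\sum\log\mu(\lambda_n^*)/(1+n^2)>-\infty$ forces $T_\mu\ge2\pi d$; see the general sufficient condition in [P2], and [P3, §5]. We prove the converse. Given $0<2\pi d<T_\mu$, we construct such a sequence.

**The partition.** Let $c=1/6$. Let $\mathcal F$ consist of the $(d,c)$-thin intervals and the intervals with $|I|\le(1+3/d)|z_I|^{1/2}$. It is short, by Theorem 1 and (S1).

The parents of its members cover $\mathbb R$ and form a short family. Every point lies in only finitely many of them, since all sufficiently long dyadic intervals containing a given point have weight $4/5$. So the maximal parents form a partition $\mathcal P$ of $\mathbb R$.

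By maximality, no member of $\mathcal P$ lies in $\mathcal F$. In particular, the lengths tend to infinity. The point $0$ is an endpoint, and $\operatorname{dist}(0,I)\asymp|z_I|$ for all but two members. Hence $\mathcal P$ is a short partition.

**The points.** We use a weighted version of Leja's greedy construction. Fix $I\in\mathcal P$, and put $L=|I|$, $n=\lceil dL\rceil$ and $\beta=c^n/2$. Note that $\log(1/\beta)=O(L)$.

Let $Q$ be monic of degree $j\le n$ with zeros in $I$. Since $I$ is not thin, testing with $Q(x)(x-x_I)^{n-j}$ gives

$$\int_I|Q/L^j|^2\,d\mu>4\beta^2 .$$

We have $|Q|\le L^j$ on $I$ and $\mu(I)\le1$. So the set $Y=\{x\in I:|Q|\ge\beta L^j\}$ has measure at least $3\beta^2$. Cut $I$ into $\lceil6/\beta\rceil\le7/\beta$ equal pieces. One of them meets $Y$ in measure at least $\beta^3/3$. Choose a point of $Y$ in that piece.

Start with $Q=1$, and at each later step let the zeros of $Q$ be the points already chosen. This produces $\xi_0,\dots,\xi_n\in I$ with

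$$\prod_{l<j}\frac{|\xi_j-\xi_l|}L\ge\beta,\qquad\mu\Big(\Big[\xi_j-\frac{\beta L}6,\ \xi_j+\frac{\beta L}6\Big]\Big)\ge\frac{\beta^3}3. \tag{11}$$

Each factor in the product is at most $1$, so the points are $\beta L$-separated. Discard the leftmost and the rightmost. Let $\Lambda$ consist of the remaining points, taken over all $I\in\mathcal P$.

**Verification.** Each $I\in\mathcal P$ contains $\Delta=n-1=dL+O(1)$ points of $\Lambda$. By (11), the corresponding numerator in (1) equals

$$\Delta\log L+\sum_{\lambda\ne\lambda'\in\Lambda\cap I}\log\frac L{|\lambda-\lambda'|}\le n\log L+2n\log\frac1\beta=O(L^2).$$

Since $\mathcal P$ is short, $\Lambda$ is $d$-uniform.

Because the extreme points were discarded, each $\lambda\in\Lambda\cap I$ is at distance at least $\beta L$ from the rest of $\Lambda$. So $\lambda^*$ contains the interval in (11). Hence $\sum_{\lambda\in\Lambda\cap I}\log\mu(\lambda^*)\ge-CL^2$, and

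$$\sum_k\frac{\log\mu(\lambda_k^*)}{1+k^2}\ge-C'\sum_{I\in\mathcal P}\frac{|I|^2}{1+\operatorname{dist}^2(0,I)}>-\infty .\qquad∎$$
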